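\documentclass[10pt]{amsart}
\usepackage{amssymb,a4wide}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}\newcommand{\cZ}{\mathcal Z}\newcommand{\bX}{\mathbb X}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\nil}{nil}\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Ser}{Ser}\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
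\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Hereditary categories without Serre duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cA$ be an Ext-finite hereditary abelian category over an algebraically closed field. We show that if $\cA$ is connected and finitely generated, then it is derived equivalent to the category of nilpotent representations of a finite quiver or to the category of coherent sheaves on a weighted projective curve. We assume no Serre duality, no chain condition and no condition on the Grothendieck group. It follows that every Ext-finite hereditary category is a directed union of finite direct sums of categories of these two kinds. We also classify all numerically finite hereditary categories.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field. All categories are $k$-linear and essentially small. An abelian category is \emph{hereditary} if $\Ext^2(-,-)=0$, and \emph{Ext-finite} if all its Hom and Ext spaces are finite-dimensional. There are two basic families of categories with these properties:
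\begin{enumerate}
\item the category $\nil Q$ of finite-dimensional nilpotent representations of a quiver $Q$ with finitely many arrows between any two vertices, where loops and oriented cycles are allowed;
\item the category $\coh\bX$ of coherent sheaves on a weighted projective curve $\bX$, that is, of coherent modules over a sheaf of hereditary orders on a smooth projective curve.
\end{enumerate}

A series of results shows that, under additional hypotheses, there is little else. Lenzing \cite{Le} treated noetherian categories with a tilting complex, and Happel \cite{Ha} all hereditary categories with a tilting object. Reiten and Van den Bergh \cite{RV} classified the noetherian ones with Serre duality. Van Roosmalen \cite{vR} classified those with Serre duality that are \emph{numerically finite}, meaning that the Euler form has finite rank.

All these hypotheses include or imply Serre duality. This is a real restriction: it excludes the quiver with two loops, for instance. Without Serre duality, the results we know of assume that the category has finite length \cite{Ga}, or that it is already embedded in the coherent sheaves on a curve (Elagin and Lunts \cite{EL}, Elagin \cite{El}).

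In this paper we remove the hypothesis. A full subcategory is \emph{wide} if it is closed under kernels, cokernels and extensions. We say that $\cA$ is \emph{finitely generated} if some object lies in no proper wide subcategory. For hereditary $\cA$, this means that $D^b\cA$ has a classical generator.

\begin{theorem}\label{A}
Let $\cA$ be a connected, finitely generated, Ext-finite hereditary category. Then $\cA$ is derived equivalent to either
\begin{enumerate}
\item $\nil Q$ for a finite quiver $Q$, or
\item $\coh\bX$ for a weighted projective curve $\bX$.
\end{enumerate}
\end{theorem}

Any finite set of objects generates a finitely generated wide subcategory. The theorem therefore describes the local structure of \emph{every} Ext-finite hereditary category.

\begin{corollary}\label{union}
Every Ext-finite hereditary category is a directed union of wide subcategories, each derived equivalent to a finite direct sum of categories from Theorem \ref{A}.
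\end{corollary}

We also obtain the classifications of \cite{vR} with Serre duality left out. In a numerically finite category, the length of an exceptional sequence is at most the rank of the Euler form, so the next theorem applies to it.

\begin{theorem}\label{B}
Let $\cA$ be a connected Ext-finite hereditary category in which exceptional sequences have bounded length. Then $\cA$ is derived equivalent to $\nil Q$ for a possibly infinite quiver $Q$, or to $\coh\bX$ for a weighted projective curve $\bX$.

If $\cA$ has no exceptional objects, then either $\cA\cong\nil Q$ where $Q$ has a loop at every vertex, or $\cA$ is derived equivalent to $\coh X$ for a smooth projective curve $X$ of positive genus.
\end{theorem}

There are two difficulties. We have no Auslander--Reiten translation, and thus no tubes or canonical sheaf to start from. Moreover, it is not clear in advance that a finitely generated category is numerically finite, since direct summands of kernels and cokernels might produce new classes forever. Perpendicular induction is therefore unavailable. The proof has three steps.

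In \S\ref{sec:curves} we show how curves arise. Let $S$ be an object with $\End S\cong k\cong\Ext^1(S,S)$. If arbitrarily long self-extensions of $S$ embed in a single object, then $S$ lies in a subcategory derived equivalent to a smooth projective curve. We build the curve from a filtered algebra of linear growth. This construction goes back to Krichever and Mumford \cite{Mu}, and was used for spherical objects by van Roosmalen \cite{vR08} and Polishchuk \cite{Po}. Here the sphericity of $S$ is not given and must be proved.

Once the saturated cases are set aside, we must show that every object generates a category of finite length. We call a Serre subcategory $\cS$ \emph{locally finite} if all its objects have this property. In \S\ref{sec:enlarge} we prove that local finiteness survives adjoining a rigid object, or an object that is simple modulo $\cS$. This replaces perpendicular induction.

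In \S\ref{sec:class} we show that if $\cS\ne\cA$ contains all rigid objects, then $\cA/\cS$ has a simple object. Hence a maximal $\cS$ is all of $\cA$. As in \cite[\S3]{vR}, we start from an object with $\dim\Ext^1(X,X)$ minimal. In place of the maps $X\to\tau X$ used there, we use the linear algebra behind Clifford's theorem on special divisors.

The main theorem of \cite{vR}, and through it \cite{Ha} and \cite{RV}, is an input to our proof. It is used in Proposition \ref{classical}.

\section{Preliminaries and first results}

From now on, $\cA$ is an Ext-finite hereditary category. It is Krull--Schmidt, and every object of $D^b\cA$ is the direct sum of its shifted cohomology objects. Every statement below has a dual, obtained by passing to $\cA^{\mathrm{op}}$.

\subsection{Hereditary categories}
We write
\[h(X,Y)=\dim\Hom(X,Y),\quad e(X,Y)=\dim\Ext^1(X,Y),\quad \chi=h-e,\quad e(X)=e(X,X).\]
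An object $X$ is \emph{rigid} if $e(X)=0$, and a \emph{brick} if $\End X\cong k$. A \emph{semibrick} is a family of pairwise Hom-orthogonal bricks.

We use the following form of heredity without further mention: \emph{if $X'$ is a subobject of $X$ and $Y'$ is a quotient of $Y$, then $\Ext^1(X,Y)\to\Ext^1(X',Y')$ is surjective.}

The first lemma is a form of \cite[Lemma 4.1]{HR}.

\begin{lemma}\label{HR}
Let $g\colon X\to Y$ be a morphism with $Y$ indecomposable and $\Ext^1(Y,X)=0$. Then $g$ is an epimorphism or $\ker g$ is a direct summand of $X$.
\end{lemma}

\begin{proof}
Let $K$ and $I$ be the kernel and image of $g$. The sequence $0\to K\to X\to I\to0$ is the pullback of a sequence $0\to K\to W\to Y\to0$. The resulting sequence $0\to X\to W\oplus I\to Y\to0$ splits. As $\End Y$ is local, one of $I\to Y$ and $W\to Y$ is a split epimorphism. In the second case, $X\to I$ splits as well.
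\end{proof}

\begin{lemma}\label{ineq}
For subobjects $Y'\subseteq Y$ and $Z'\subseteq Z$ with quotients $Y''$ and $Z''$, we have
\[e(Y,Z)\ge e(Y',Z')+e(Y'',Z'')-\chi(Y',Z'').\]
If $\Hom(Y',Z'')=0$, the right-hand side equals both $e(Y',Z)+e(Y'',Z'')$ and $e(Y',Z')+e(Y,Z'')$.
\end{lemma}

\begin{proof}
Let $\delta\colon\Hom(Y',Z'')\to\Ext^1(Y'',Z'')$ be the connecting map. Then $e(Y,Z'')=e(Y',Z'')+e(Y'',Z'')-\rk\delta$. The kernel of the surjection $\Ext^1(Y,Z)\to\Ext^1(Y,Z'')$ is the cokernel of $\Hom(Y,Z'')\to\Ext^1(Y,Z')$. It maps onto the cokernel of $\ker\delta\to\Ext^1(Y',Z')$, so it has dimension at least $e(Y',Z')-\dim\ker\delta$. Adding gives the inequality. The last claim follows from the long exact sequences.
\end{proof}

\begin{lemma}[{\cite[Propositions 3.1 and 3.2]{vR}}]\label{brick}
Every nonzero object $X$ admits a brick $J$ that is both a subobject and a quotient of $X$. If $X$ is indecomposable and not a brick, then $e(J)<e(X)$.
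\end{lemma}

We also need Hopf's lemma. It holds because a linear subspace disjoint from a projective variety, here the Segre variety of $U\otimes W^*$, has codimension greater than the dimension of that variety.

\begin{lemma}\label{Hopf}
Let $U\times V\to W$ be a bilinear map of nonzero finite-dimensional vector spaces such that every nonzero $u\in U$ induces a surjection $V\to W$. Then $\dim V\ge\dim U+\dim W-1$.
\end{lemma}

\subsection{Wide and Serre subcategories}
We write $\gen G$ for the wide subcategory generated by $G$, and $\Ser(G)$ for the Serre subcategory generated by $G$. The objects of $\Ser(G)$ are filtered by subquotients of $G$. Hence each of them lies in a wide subcategory generated by finitely many subobjects of $G$, and also in one generated by finitely many quotients of $G$.

A wide subcategory $\cC$ is again hereditary, and $\cC\mapsto D^b\cC$ is a bijection onto the thick subcategories of $D^b\cA$ \cite{Br}. The perpendicular categories $\cC^\perp$ and ${}^\perp\cC$ are defined by the vanishing of both Hom and $\Ext^1$. They are wide.

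The wide subcategory generated by a semibrick has finite length, and its simple objects are the given bricks \cite{Ri}. An Ext-finite hereditary category of finite length is equivalent to $\nil Q$, where $Q$ is its Ext-quiver (\cite{Ga}, see also \cite[Theorem C]{El}). If it is finitely generated, then $Q$ is finite. A wide subcategory of a category of finite length has finite length.

\subsection{Classical categories}
We call a hereditary category \emph{classical} if it is a finite direct sum of categories, each derived equivalent to $\nil Q$ for a finite \emph{acyclic} quiver $Q$, or to $\coh\bX$. This class is closed under passing to opposite categories.

Classical categories are finitely generated, numerically finite and saturated \cite{BK,RV}. In particular, they have Serre duality, and for a classical wide subcategory $\cC\subseteq\cA$ the embedding $D^b\cC\to D^b\cA$ has both adjoints.

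\begin{proposition}\label{classical}
Let $\cC\subseteq\cA$ be a classical wide subcategory, possibly zero.
\begin{enumerate}
\item If $\cC$ has finite length, then $\cC\cong\nil Q$ for a finite acyclic quiver $Q$.
\item If $\cC$ is connected and has a nonzero projective or injective object, then $\cC$ has finite length.
\item If $T$ is a rigid object of $\cC^\perp$ or of ${}^\perp\cC$, then $\gen{\cC,T}$ is classical.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $\nil Q$ is saturated, then the exact functors $M\mapsto M_v^*$ at the vertices $v$ are representable. So the simple objects have finite-dimensional injective hulls, and $Q$ is acyclic.

(2) This is proved in \cite[\S6.1]{vR}.

(3) By Lemma \ref{HR}, the indecomposable summands of $T$ can be ordered into an exceptional sequence, so we may assume that $T$ is exceptional. Then $D^b\gen{\cC,T}$ has a semi-orthogonal decomposition into saturated categories. It is therefore saturated and has a Serre functor \cite{BK}, and it is numerically finite \cite[\S4.2]{vR}. It has finitely many components, because it is finitely generated. The main theorem of \cite{vR} states that a connected numerically finite hereditary category with Serre duality is classical or derived equivalent to a tube. Tubes are not saturated, by the proof of (1).
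\end{proof}

\begin{lemma}\label{univ}
Let $\cC\subseteq\cA$ be classical. For every $F\in\cA$ there is an exact sequence
\[0\to Y\to X\to F\to F^+\to I\to0\]
with $X,I\in\cC$ and $Y,F^+\in\cC^\perp$, in which $X\to F$ is universal among morphisms from $\cC$ to $F$. Moreover:
\begin{enumerate}
\item the cokernel of $X\to F$ receives no nonzero morphisms from $\cC$, and $Y$ is rigid;
\item if $\Hom(\cC,F)=0$, then $X=0$ and $I$ is injective in $\cC$;
\item if $F$ is a quotient of an object of $\cC$, then $\gen{\cC,F}=\gen{\cC,Y}$ is classical.
\end{enumerate}
In particular, $\Ser(\cC)$ is the directed union of the classical categories in (3).
\end{lemma}

\begin{proof}
The right adjoint of $D^b\cC\to D^b\cA$ sends $F$ to a complex $X\oplus I[-1]$, and the sequence is the cohomology sequence of the decomposition triangle. The cokernel of $X\to F$ embeds in $F^+$. The object $Y$ is rigid since $\Ext^1(X,Y)=0$ and $Y\subseteq X$. In (2), we have $X=Y\in\cC\cap\cC^\perp=0$, and $\Ext^1(C,I)\cong\Ext^2(C,F)=0$ for $C\in\cC$. In (3), the map $X\to F$ is surjective and Proposition \ref{classical} applies.
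\end{proof}

\begin{proposition}\label{factor}
Suppose that $\cA$ is connected and contains a connected classical wide subcategory $\cC$ that does not have finite length. Then $\cA=\Ser(\cC)$.
\end{proposition}

\begin{proof}
Let $\cC'=\gen{\cC,F}$ be as in Lemma \ref{univ}(3). It is connected and does not have finite length, so it has no nonzero projectives or injectives. By Lemma \ref{univ}(2) and its dual, an object that is Hom-orthogonal to $\cC'$ on both sides lies in $\cC'^\perp\cap{}^\perp\cC'$.

Let $G\in\cA$ be indecomposable. Let $G_0\subseteq G$ be the image of the universal morphism from $\cC'$, and let $K=G_1/G_0$ be the kernel of the universal morphism from $G/G_0$ to $\cC'$. By Lemma \ref{univ}(1) and its dual, $K\in\cC'^\perp\cap{}^\perp\cC'$. Now $G_0$ is a quotient, and $G/G_1$ a subobject, of an object of $\cC'$. Hence $\Ext^1(K,G_0)=0=\Ext^1(G/G_1,K)$, and $K$ is a direct summand of $G$.

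Thus $G$ either lies in $\Ser(\cC)$ or is orthogonal on both sides to every $\cC'$, and hence to $\Ser(\cC)$. Connectedness excludes the second possibility.
\end{proof}

\section{Spherical objects and curves}\label{sec:curves}

In this section, $S$ is a brick with $e(S)=1$. The category $\cT=\gen S$ is equivalent to the category of finite-dimensional nilpotent $k[t]$-modules. We say that $S$ is \emph{spherical on} $Y$ if the composition pairing
\[\Hom(Y[i],S[1])\times\Hom(S,Y[i])\to\Ext^1(S,S)\cong k\]
is perfect for all $i$. By the five lemma, these objects $Y$ form a wide subcategory. It contains $S$.

\begin{theorem}\label{Prufer}
Suppose that some $F\in\cA$ has subobjects in $\cT$ of arbitrarily large length. Then $S$ lies in a wide subcategory that is derived equivalent to $\coh X$ for a smooth projective curve $X$.
\end{theorem}

The proof occupies \S\S\ref{ss:rank}--\ref{ss:curve}.

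\subsection{Finding an object on which $S$ is spherical}\label{ss:rank}
Let $A\subseteq F$ be an object of $\cT$ of length $m$. For every $Y\in\cA$ we have
\[m\chi(Y,S)=\chi(Y,A)\le h(Y,F),\qquad m\chi(S,Y)=\chi(A,Y)\ge-e(F,Y).\]
Since $m$ is unbounded, the additive functions $\rho_1=\chi(S,-)$ and $\rho_2=-\chi(-,S)$ are nonnegative on $\cA$. They vanish on $S$, and hence on its subquotients. Also $\rho_1(F)>0$, because $m\rho_1(F)\ge h(A,A)-e(F)\ge m-e(F)$.

Call $Y$ \emph{clean} if every nonzero morphism $S\to Y$ is injective. A proper quotient $I$ of $S$ has $\Hom(I,S)=0$ and $\rho_2(I)=0$, so $\Ext^1(I,S)=0$. This has two consequences.
\begin{itemize}
\item For any $Y$, let $P$ be the sum of the images of the noninjective morphisms $S\to Y$. Then $\Ext^1(I,P)=0$ for all such $I$, so $Y/P$ is clean.
\item The quotient of a clean object by a subobject in $\cT$ is clean.
\end{itemize}
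By the second point and induction on a basis, the evaluation map $\Hom(S,Y)\otimes S\to Y$ is injective when $Y$ is clean. Its cokernel $Y(1)$ is clean and depends functorially on $Y$. We write $Y(m)$ for the iterates.

Call a clean object $L$ \emph{adapted} if $\Ext^1(S,L)=0=\Hom(L,S)$. Then $\rho_1(L)=h(S,L)$ and $\rho_2(L)=e(L,S)$. As nonzero morphisms $S\to L$ are injective, the pairing $\Ext^1(L,S)\times\Hom(S,L)\to k$ is nondegenerate in the second variable. Thus $\rho_2(L)\ge\rho_1(L)$.

\emph{Every $Y$ with $\rho_1(Y)>0$ has an indecomposable adapted subquotient $L$ with $\rho_1(L)>0$.} Indeed, we may assume that $Y$ is clean. Lemma \ref{ineq} gives
\[e(Y(1))\le e(Y)-h(S,Y)\,e(S,Y).\]
Since $h(S,Y(m))\ge\rho_1(Y)>0$ for all $m$, we get $\Ext^1(S,Y(m))=0$ for some $m$. Let $L$ be an indecomposable summand of $Y(m)$ with $\rho_1(L)>0$. By Lemma \ref{HR}, a nonzero morphism $L\to S$ would be injective or surjective. The first contradicts $\rho_1(L)>0$, and the second contradicts $e(S)\ne0$. So $L$ is adapted.

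In particular, $\rho_1$ vanishes on the Serre subcategory $\cZ=\{Y\mid\rho_2(Y)=0\}$. Among the objects with $\rho_1>0$, choose $L$ with $s=\rho_2(L)$ minimal. We may take $L$ adapted and indecomposable. Put $r=\rho_1(L)\le s$. For $K\subseteq L$, one of $K$ and $L/K$ has $\rho_1>0$, so the other lies in $\cZ$. Thus $L$ is simple in $\cA/\cZ$.

A quotient $J\in\cZ$ of $L$ satisfies $\Ext^1(S,J)=0=\Hom(J,S)$ and $\rho_1(J)=\rho_2(J)=0$. Therefore
\begin{equation}\label{orth}
\RHom(S,J)=0=\RHom(J,S),
\end{equation}
and every morphism $J\to L(m)$ lifts to $L$.

The objects $L(m)$ are adapted. They are indecomposable, since a summand in $\cZ$ would lift to a summand of $L$. A nilpotent endomorphism of $L(m)$ has its image in $\cZ$, so it is induced by an endomorphism of $L$. Hence
\[h(L,L)\ge h(L(m),L(m))\ge\chi(L(m),L(m))=\chi(L,L)+mr(s-r)\]
for all $m$. We conclude that $s=r$, so $S$ is spherical on $L$.

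We now replace $\cA$ by $\gen{S,L}$, so that $S$ is spherical on every object. Then $S$ is simple, because a nonzero proper quotient $I$ would have $\Hom(S,I)\ne0=\Ext^1(I,S)$. Thus $\cT$ is a Serre subcategory and every object is clean.

\subsection{A filtered algebra}
Put $V(Y)=\Hom(S,Y)$. For adapted $Y$, the connecting map and a choice of generator of $\Ext^1(S,S)$ give a natural isomorphism $V(Y(1))\cong V(Y)$.

Let $Y,Y'$ be adapted and let $g\colon Y\to Y'(1)$. The obstruction to lifting $g$ to $Y'$ lies in $\Ext^1(Y,S)\otimes V(Y')$. The perfect pairing identifies this space with $\Hom_k(V(Y),V(Y'))$, and the obstruction with $V(g)$. Hence
\begin{equation}\label{lift}
g\text{ lifts to }Y'\iff V(g)=0\iff g\text{ factors through }Y(1).
\end{equation}
It follows that $Y\mapsto Y(1)$ is fully faithful on adapted objects. It preserves $\chi$, and so it preserves $e(-,-)$.

The quotient $\bar\cA=\cA/\cT$ is hereditary, and $D^b\bar\cA$ is the Verdier quotient of $D^b\cA$ by $D^b\cT$ \cite{Mi}. Since $\varinjlim\Ext^*(S,L(n))=0$, we have
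\[\Ext^i_{\bar\cA}(Y,L)=\varinjlim_n\Ext^i(Y,L(n)).\]
In particular, $R=\End_{\bar\cA}L$ is the increasing union of the spaces $R_n=\Hom(L,L(n))$, $n\ge0$. The product of $g\in R_m$ and $f\in R_n$ is $g(n)\circ f$.

By \eqref{lift}, the functor $V$ induces an embedding $R_n/R_{n-1}\to\End_kV(L)$ for $n\ge1$. These embeddings are multiplicative. Since $\dim R_n\ge\chi(L,L(n))=\chi(L,L)+nr^2$, they are bijective for $n\gg0$. So $R$ is infinite-dimensional and has linear growth.

Let $N$ be the kernel of the map from $R$ to the division ring $\End_{\cA/\cZ}L$. By \eqref{orth}, we have $N\subseteq R_0$. The space $M=\Ext^1_{\bar\cA}(L,L)$ is a quotient of $\Ext^1(L,L)$. Thus $M$ and $N$ are finite-dimensional.

\begin{lemma}
The object $L$ can be chosen so that $M=0$ and $N=0$.
\end{lemma}

\begin{proof}
We work in $\bar\cA$. Every finite-dimensional $R$-module is annihilated by an element outside $N$. Choose $f\in R\setminus N$ with $Mf=0$, and let $K\in\cZ$ and $I$ be its kernel and image. The map $f^*$ factors as $M\twoheadrightarrow\Ext^1_{\bar\cA}(I,L)\to M$, so the second arrow is zero. Therefore the connecting map $\Hom_{\bar\cA}(K,L)\to\Ext^1_{\bar\cA}(I,L)$ is surjective.

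The space $\Hom_{\bar\cA}(K,L)$ is finite-dimensional, because $h(K,L(n))\le\chi(K,L)+e(K,L)$ for all $n$. Choose $g\in R\setminus N$ annihilating it, and let $I'$ be the image of $g$. Then the surjection $\Ext^1_{\bar\cA}(I,L)\to\Ext^1_{\bar\cA}(I,I')$ is zero. The image $L'$ of $fg$ is a subobject of $I$ and a quotient of $I'$, so $\Ext^1_{\bar\cA}(L',L')=0$.

We can represent $L'$ in $\cA$ by a quotient of $L$. It is adapted and isomorphic to $L$ modulo $\cZ$. Its unique indecomposable summand outside $\cZ$ has all the properties required of $L$, and has $M=0$. We replace $L$ by this summand.

Now $\Ext^1(L,L(n))=0$ for $n\gg0$. By \eqref{orth}, a nonzero element of $N$ factors through a morphism $L(n)\to L$ whose image is a nonzero object of $\cZ$. Such a morphism is neither injective nor surjective, contrary to Lemma \ref{HR}.
\end{proof}

Thus $R$ is a domain of linear growth. A finitely generated prime algebra of Gelfand--Kirillov dimension one is finite over its center \cite{SW}. Applying this and Tsen's theorem to the finitely generated subalgebras of $R$, we see that $R$ is commutative. Hence $r=1$. So $R_0=k$, and $\gr R$ is a graded subalgebra of $k[t]$ of finite codimension.

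\subsection{Identifying the curve}\label{ss:curve}
The Rees algebra $\bigoplus_nR_n$ is finitely generated, and $X=\operatorname{Proj}\bigoplus_nR_n$ is an integral projective curve. It is the union of $\operatorname{Spec}R$ and a single point $\infty$. This point is smooth, its local ring being the valuation ring of $-\deg$. Writing $\cO(n)=\cO_X(n\infty)$, we have $H^0(X,\cO(n))=R_n$ (compare \cite{Mu}).

Let $\cP$ be the category of finite direct sums of the $\cO(n)$ with $n\ge0$. Since $\Hom(L(i),L(j))=R_{j-i}$ for $i\le j$, there is an additive functor $\cP\to\cA$ with $\cO(n)\mapsto L(n)$. It extends to an exact functor $\Phi\colon K^b(\cP)\to D^b\gen{S,L}$.

For $j-i\gg0$, both $\Ext^1(L(i),L(j))$ and $H^1(X,\cO(j-i))$ vanish. So if all twists occurring in a complex $P'$ are sufficiently large compared with those in $P$, then
\begin{equation}\label{three}
\Hom_{\Perf X}(P,P')\cong\Hom_{K^b(\cP)}(P,P')\cong\Hom(\Phi P,\Phi P').
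\end{equation}
For every $n\ge0$, the objects $L(n)$ and $L(n+1)$ generate $\gen{S,L}$. By \eqref{three}, it follows that $\Phi$ kills acyclic complexes. Thus $\Phi$ factors through the Verdier quotient $\cQ$ of $K^b(\cP)$ by these complexes.

A base point free pencil gives an exact sequence $0\to\cO\to\cO(d)^2\to\cO(2d)\to0$ with $d>0$. Tensoring with it repeatedly, we find a quasi-isomorphism from any complex in $K^b(\cP)$ to one with arbitrarily large twists. By \eqref{three} and the calculus of fractions, the functors from $\cQ$ to $\Perf X$ and to $D^b\gen{S,L}$ are therefore fully faithful. In both cases the image generates the target as a thick subcategory. Passing to idempotent completions \cite{BS}, we obtain $\Perf X\cong D^b\gen{S,L}$.

It remains to see that $X$ is smooth. Let $y\in X$ be a closed point, and let $P$ be an indecomposable perfect complex supported at $y$. If its minimal free resolution over $\cO_{X,y}$ has length $\ell$, then $\Hom(P,P[\ell])\ne0$. Heredity forces $\ell\le1$, so $P$ is a shift of a module of finite projective dimension. Apply this to the summands of the Koszul complex on generators of the maximal ideal. It follows that the residue field has finite projective dimension. This proves Theorem \ref{Prufer}. \qed

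\subsection{Spherical pairs}
The following variant covers, for example, hearts of irrational slope on an elliptic curve. The $t$-structure in its proof is modeled on the one in \cite[\S4.4]{vR}.

\begin{corollary}\label{pair}
Suppose that $S$ is spherical on an object $L$ with $\Hom(L,S)\ne0=\Ext^1(L,S)$. Then $S$ lies in a classical wide subcategory.
\end{corollary}

\begin{proof}
We may assume that $L$ is indecomposable and that $\cA=\gen{S,L}$. The twist functor $T_S$ is then an autoequivalence of $D^b\cA$ with $T_SS\cong S$ \cite{ST}. Put $L_n=T_S^nL$ and $r=h(L,S)$. There are triangles $L_n\to L_{n+1}\to S^r\to L_n[1]$, so $L_n\in\cA$ for $n\ge0$.

A \emph{path} is a sequence of indecomposable objects in which each step is a nonzero morphism or a suspension. There is no path from $\cA$ to $\cA[-1]$. Applying a high power of $T_S$, we see that there is no path from $L_a$ to $L_b[-1]$ for any $a,b\in\mathbb Z$.

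The indecomposable objects admitting a path from some $L_a$ therefore generate the aisle of a split $t$-structure whose heart $\cH$ contains all $L_n$. It is bounded, since $L_0$ and $L_1$ generate. Hence $\cH$ is hereditary and $D^b\cH\cong D^b\cA$ \cite[\S4.4]{vR}.

As $S$ is indecomposable, the triangles show that either $S\in\cH$ or $S[-1]\in\cH$. In the first case, $L_0$ has the quotients $L_0/L_{-m}\in\gen S$ of length $mr$. In the second case, it has the subobjects $\ker(L_0\to L_m)\in\gen{S[-1]}$ of length $mr$. Apply Theorem \ref{Prufer} or its dual to $\cH$.
\end{proof}

\section{Subcategories of finite length}\label{sec:length}

In view of Proposition \ref{factor}, we impose the following self-dual condition from here to the end of \S\ref{ss:simple}:
\begin{equation}\tag{N}
\text{every classical wide subcategory of $\cA$ has finite length.}
\end{equation}

\subsection{Gluing along a classical subcategory}

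\begin{lemma}\label{acyclic}
Let $\cC\subseteq\cA$ be a finitely generated wide subcategory of finite length. Then $\cC$ is generated by a subcategory $\cC_0\cong\nil Q_0$, with $Q_0$ finite and acyclic, together with a finite semibrick of nonrigid objects in ${}^\perp\cC_0$.
\end{lemma}

\begin{proof}
Let $\cC_0$ be generated by a maximal set of simple objects of $\cC$ spanning an acyclic subquiver. For each remaining simple object $S$, the dual of Lemma \ref{univ} gives a sequence $0\to P\to S^-\to S\to0$ with $P\in\cC_0$ and $S^-\in{}^\perp\cC_0$. For two such simple objects we have
\[\Hom(S_1^-,S_2^-)\cong\Hom(S_1^-,S_2)\cong\Hom(S_1,S_2),\]
so the objects $S^-$ form a semibrick. If $S^-$ were rigid, then $\gen{\cC_0,S}$ would be classical. Its quiver would be acyclic, contrary to maximality.
\end{proof}

\begin{lemma}\label{glue}
Let $\cC\subseteq\cA$ be classical.
\begin{enumerate}
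\item If $(S_i)$ is a semibrick of nonrigid objects in ${}^\perp\cC$, then $\cC$ and the $S_i$ generate a category of finite length.
\item If $E\in{}^\perp\cC$ and $\gen E$ has finite length, then $\gen{\cC,E}$ has finite length.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $X_i\to S_i$ be the universal morphism from $\cC$. It is not surjective, since $\Ext^1(S_i,X_i)=0$ and $S_i$ is not rigid. By Lemma \ref{HR}, its kernel is a summand of $X_i$. The kernel also lies in $\cC^\perp$, so it is zero. The nonzero objects $\bar S_i=S_i/X_i$ are Hom-orthogonal to $\cC$ on both sides, and
\[\Hom(\bar S_i,\bar S_j)\subseteq\Hom(S_i,\bar S_j)\cong\Hom(S_i,S_j).\]
So the $\bar S_i$ and the simple objects of $\cC$ form a generating semibrick.

(2) Apply Lemma \ref{acyclic} to $\gen E$. The category $\gen{\cC,\cC_0}$ is classical by Proposition \ref{classical}, and (1) applies to it.
\end{proof}

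\subsection{Torsion subobjects}

\begin{definition}
A Serre subcategory $\cS\subseteq\cA$ is \emph{locally finite} if $\gen E$ has finite length for every $E\in\cS$.
\end{definition}

The objects of $\cS$ need not have finite length in $\cA$. For rigid $T$, the category $\Ser(T)$ is locally finite by Lemma \ref{univ} and (N).

\begin{proposition}\label{torsion}
Let $\cS$ be locally finite and let $E\in\cS$. Every $F\in\cA$ has a subobject $t_EF$, finitely filtered by quotients of $E$, with $\Hom(E,F/t_EF)=0$. Dually, $F$ has a subobject $u_EF$ with $\Hom(u_EF,E)=0$, such that $F/u_EF$ is finitely filtered by subobjects of $E$.
\end{proposition}

\begin{proof}
We first prove the statement for $E=S_1\oplus\dots\oplus S_q$, where $(S_i)$ is a semibrick of nonrigid objects. If it fails, there is an infinite chain $0=A_0\subset A_1\subset\cdots$ in $F$ in which each $I_m=A_m/A_{m-1}$ is a nonzero quotient of some $S_i$.

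We have $\chi(I_m,E)\le0$. Indeed, $\Hom(I_m,E)=0$ if $I_m$ is a proper quotient, and $\chi(S_i,E)=1-e(S_i,E)$. On the other hand, $\chi(F/A_m,E)\le h(F,E)$. After dividing by some $A_m$, we may therefore assume that $\chi(I_m,E)=0$ for all $m$.

If $I_m$ is a proper quotient, then $\Ext^1(I_m,E)=0$, and so $A_m\cong A_{m-1}\oplus I_m$. As $h(E,A_m)\le h(E,F)$, this happens only finitely often. We may thus assume that each $I_m$ is some $S_i$ with $e(S_i,E)=e(S_i)=1$. There are no extensions between distinct such $S_i$. So for one of them, say $S$, the object $F$ has subobjects in $\gen S$ of unbounded length.

By Theorem \ref{Prufer}, $S$ lies in a classical subcategory $\cC$. All these subobjects embed in the source of the universal morphism from $\cC$ to $F$. This contradicts (N).

Now let $E$ be arbitrary. It suffices to find a subobject $A\in\cS$ of $F$ with $\Hom(E,F/A)=0$. The iterated images of $E$ in $F$ are then subobjects of $A$ in the category $\gen{E,A}$, which has finite length.

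By the dual of Lemma \ref{acyclic}, $\gen E$ is generated by a classical category $\cC_0$ and a semibrick of nonrigid objects $S_i\in\cC_0^\perp$. Every simple object of $\gen E$ either lies in $\cC_0$, or embeds in some $S_i$ with cokernel in $\cC_0$. Let $F\to F^+$ be as in Lemma \ref{univ} for $\cC_0$. The first part, applied in $\cC_0^\perp$, gives a subobject $A^+\in\cS$ of $F^+$ with $F^+/A^+\in\cC_0^\perp$ and $\Hom(S_i,F^+/A^+)=0$ for all $i$. Then $\Hom(E,F^+/A^+)=0$, and we take for $A$ the preimage of $A^+$ in $F$.
\end{proof}

The subobjects $t_EF$ and $u_EF$ are functorial in $F$. Note that $\Hom(t_EY,Z/t_EZ)=0$ and $\Hom(u_EY,Z/u_EZ)=0$ for all $Y,Z$.

\section{Enlarging locally finite subcategories}\label{sec:enlarge}

Throughout this section, $\cS$ is a locally finite Serre subcategory.

\subsection{Reduced objects}
A \emph{peeling} is one of the additive functors $F\mapsto F/t_EF$ or $F\mapsto u_EF$, with $E\in\cS$. Peelings do not change objects or morphisms modulo $\cS$. By Lemma \ref{ineq}, every peeling $P$ satisfies
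\[e(PY,PZ)\le e(Y,Z)\quad\text{for all }Y,Z.\]

We call $G$ \emph{stable} if no sequence of peelings lowers $e(G)$. We call $G$ \emph{reduced} if, in addition, it has no nonzero summand in $\cS$. Peelings and summands of stable objects are stable. Every object can be made reduced by peeling it and then deleting its summands in $\cS$.

\begin{lemma}\label{stable}
Let $G$ be stable.
\begin{enumerate}
\item If $K\in\cS$ is a subobject of $G$, then $\Ext^1(K,G)=0$. If $Q\in\cS$ is a quotient of $G$, then $\Ext^1(G,Q)=0$.
\item If $G$ is reduced, then no nonzero endomorphism of $G$ has its image in $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lemma \ref{ineq} gives $e(G)\ge e(t_KG,G)+e(G/t_KG)$. Hence $e(t_KG,G)=0$, and we have $K\subseteq t_KG$. The second claim is dual.

(2) Otherwise, by Lemma \ref{brick}, some brick $J\in\cS$ is both a subobject and a quotient of $G$. It is rigid by (1), so $t_JG$ is the sum of the images of all morphisms $J\to G$. Since $J$ is not a summand of $G$, every composition $J\to G\to J$ is zero. Thus $J$ is a quotient of the stable object $G/t_JG$. By (1), $\Ext^1(G/t_JG,J)=0$, and hence $\Ext^1(G/t_JG,t_JG)=0$. So $t_JG$ is a nonzero summand of $G$ in $\cS$, a contradiction.
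\end{proof}

\begin{definition}
A nonzero reduced object $F$ is an \emph{atom} if every reduced object $F_1$ that is isomorphic to $F$ modulo $\cS$ and has $e(F_1)=e(F)$ is a brick.
\end{definition}

A reduced object that is simple modulo $\cS$ is indecomposable, and its nilpotent endomorphisms have their images in $\cS$. By Lemma \ref{stable}(2) it is a brick. Such objects are therefore atoms.

\subsection{Adjoining a simple object}
We want to make an atom Hom-orthogonal to a given part of $\cS$ by peeling it. Removing a subobject can create new quotients, and vice versa, so it is not obvious that this process ends. The orthogonality $\RHom(F,A)=0$ in the next lemma allows us to treat the two sides in turn.

\begin{lemma}\label{oneside}
Let $F$ be an atom, let $E\in\cS$, and let $A_0\in\cS$ be a subobject of $F$. There is a subobject $A\in\cS$ of $F$ containing $A_0$ such that
\[\Hom(E,F/A)=0,\qquad\RHom(A,F/A)=0,\qquad\RHom(F,A)=0,\]
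and such that $e(E,F/A)$ is minimal among all subobjects of $F$ in $\cS$.
\end{lemma}

\begin{proof}
The number $e(E,F/A)$ does not increase as $A$ grows, so we may assume that it is already minimal for $A_0$. Put $A_1=t_{E\oplus A_0}F$, and write $G=F/A_1=F_1\oplus Y$ with $F_1$ reduced and $Y\in\cS$. By Lemma \ref{stable}(1),
\[\Ext^1(A_1,G)=\Ext^1(Y,G)=\Ext^1(G,Y)=0.\]
Thus $e(F_1)=e(F)$, and $F_1$ is a brick. Also $\Ext^1(E,Y)=0$, by the minimality of $e(E,G)$.

As $Y$ is rigid, $J=t_YG$ is a quotient of a power of $Y$. Hence $\Ext^1(E\oplus A_1\oplus G,J)=0$. Let $A$ be the preimage of $J$ in $F$, so that $F/A=G/J$. Morphisms from $E\oplus A_1$ to $G/J$ lift to $G$, and so they vanish. Since $\Hom(J,G/J)=0$ as well, we get $\Hom(E\oplus A,F/A)=0$. Lemma \ref{stable}(1) gives $\Ext^1(A,F/A)=0$.

Every morphism $F\to F/A$ factors through $G$ and lifts to an endomorphism of $G=F_1\oplus Y$. Only its component in $\End F_1=k$ survives in $G/J$. Thus $\End F\to\Hom(F,F/A)$ is bijective. The surjection $\Ext^1(F,F)\to\Ext^1(F,F/A)$ is bijective too, because $e(F,F/A)=e(F/A)=e(F)$ by stability. Hence $\RHom(F,A)=0$.
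\end{proof}

\begin{proposition}\label{atom}
Let $F$ be an atom.
\begin{enumerate}
\item For every $E\in\cS$, the category $\gen{E,F}$ has finite length.
\item $\End_{\cA/\cS}F=k$.
\item If $F',A\subseteq F$ are subobjects with $F/F',A\in\cS$, then $\Ext^1(F,F)\to\Ext^1(F',F/A)$ is bijective.
\end{enumerate}
\end{proposition}

\begin{proof}
By the dual of Lemma \ref{oneside}, there is an $F'\subseteq F$ with $B=F/F'\in\cS$ such that
\[\Hom(F',E)=0,\qquad\RHom(F',B)=0,\qquad\RHom(B,F)=0,\]
and $e(F',E)$ is minimal. Now choose $A$ by applying Lemma \ref{oneside} to $E\oplus B$. Then $\Hom(B,F/A)=0$, and $\Ext^1(B,F/A)=0$ because $\Ext^1(B,F)=0$. So $\RHom(B,-)$ vanishes on $F$, on $F/A$, and hence on $A$. Together with $\RHom(F,A)=0$, this gives
\[\RHom(F',A)=0,\qquad\RHom(F',F/A)\cong\RHom(F,F/A)\cong\RHom(F,F).\]
We can take $F'$ arbitrarily small and then $A$ arbitrarily large. This proves (2) and (3).

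For (1), consider the objects $C\in\cS$ for which
\[\Ext^*(C,F/A)\to\varinjlim_{A'}\Ext^*(C,F/A')\]
is bijective, where $A'\supseteq A$ runs over the subobjects of $F$ in $\cS$. By the five lemma, they form a wide subcategory. The colimit is zero in degree $0$, and in degree $1$ it is a colimit of surjections. So this subcategory contains $E$, $A$ and $B$, and all its objects satisfy $\Hom(C,F/A)=0$.

Put $\cC=\gen{E,A,B}\subseteq\cS$. We have shown that $\Hom(\cC,F/A)=0$. The dual argument, using $\RHom(F',A\oplus B)=0$, shows that $\Hom(F',\cC)=0$.

Let $F_0$ be the image of $F'\to F/A$. It is Hom-orthogonal to $\cC$ on both sides, and it is a brick since $\End F_0\subseteq\Hom(F',F/A)=k$. Together with the simple objects of $\cC$ it forms a semibrick, so $\gen{\cC,F_0}$ has finite length. This category contains $F$, because the kernel of $F'\to F_0$ is $\ker(A\to B)\in\cC$.
\end{proof}

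\begin{corollary}\label{simple}
If $F$ has finite length in $\cA/\cS$, then $\Ser(\cS,F)$ is locally finite.
\end{corollary}

\begin{proof}
By induction on the length, we may assume that $F$ is simple modulo $\cS$. We may also assume that $F$ is reduced, and hence an atom. For each $K\subseteq F$, either $K$ or $F/K$ lies in $\cS$. So every object of $\Ser(\cS,F)$ lies in $\gen{E,F}$ for some $E\in\cS$.
\end{proof}

\subsection{Adjoining a rigid object}

\begin{proposition}\label{rigid}
If $T$ is rigid, then $\Ser(\cS,T)$ is locally finite.
\end{proposition}

\begin{proof}
It suffices to show that $\Ser(E,T)$ is locally finite for each $E\in\cS$. Put $\cW=\Ser(T)$, which is locally finite. Replacing $E$ by a subobject $E'$ with $E/E'\in\cW$ does not change $\Ser(E,T)$. We may thus assume that $e(E)$ is minimal among these subobjects. As in Lemma \ref{stable}(1), we then have $\Ext^1(E,Q)=0$ for every quotient $Q\in\cW$ of $E$.

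For $Y\in\cW$, put
\[\mu(Y)=\min\{e(E',Y)\mid E'\subseteq E,\ E/E'\in\cW\}.\]
The subobjects $E'$ are closed under intersections, and $e(E',Y)$ does not increase as $E'$ shrinks. Given a short exact sequence in $\cW$, Proposition \ref{torsion} provides an $E'$ that attains all three minima and has no nonzero morphism to the last term. Hence $\mu$ is additive. So $\cW_0=\{Y\in\cW\mid\mu(Y)=0\}$ is a Serre subcategory, and it contains all the quotients $E/E'$.

The object $T$ has length at most $\mu(T)$ modulo $\cW_0$. By Corollary \ref{simple}, it is enough to prove that $\Ser(E,\cW_0)$ is locally finite. Each of its objects lies in $\gen{E_1,Y}$ for some subobject $E_1\subseteq E^m$ and some $Y\in\cW_0$. We show that $\gen{E_1,Y}$ has finite length.

First replace $E_1$ by a subobject with quotient in $\cW_0$ and with $e(E_1)$ minimal, adding the quotient to $Y$. Then
\begin{equation}\label{top}
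\Ext^1(E_1,Q)=0\quad\text{for every quotient }Q\in\cW_0\text{ of }E_1.
\end{equation}
Since $\mu(Y)=0$, there is an $E'$ as above with $\Ext^1(E',Y)=0$. Put $E_2=E_1\cap E'^m$ and $Y_1=Y\oplus E_1/E_2\in\cW_0$. By \eqref{top}, we have $\Ext^1(E_2,Y_1)=0$.

The object $Y_1$ lies in a classical subcategory of $\cW$, which by (N) is the category of representations of an acyclic quiver. Choose a composition series of $Y_1$ there, and let $Y_2$ be the direct sum of the quotients of $Y_1$ by its terms. Then $\cC=\gen{Y_2}$ is generated by the composition factors of $Y_1$. So $\cC$ is classical, and $Y_1\in\cC\subseteq\cW_0$. Moreover, $\Ext^1(E_2,Y_2)=0$.

Let $E_3$ be the kernel of the universal morphism from $E_2$ to $\cC$. By the dual of Lemma \ref{univ}, we have $\Hom(E_3,\cC)=0$, and
\[\cC'=\gen{\cC,E_2/E_3}=\gen{Y_2,E_1/E_3}\]
is classical. The object $E_1/E_3$ is filtered by subobjects of objects of $\cC$, so $\Hom(E_3,Y_2\oplus E_1/E_3)=0$. The corresponding $\Ext^1$ vanishes by \eqref{top} and the choice of $Y_2$. Thus $E_3\in{}^\perp\cC'$.

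As $E_3\in\cS$, Lemma \ref{glue}(2) shows that $\gen{\cC',E_3}$ has finite length. This category contains $E_1$ and $Y$.
\end{proof}

\section{Simple objects and classification}\label{sec:class}

\subsection{Existence of simple objects}\label{ss:simple}

\begin{proposition}\label{exists}
Let $\cS\ne\cA$ be a locally finite Serre subcategory containing all rigid objects. Then $\cA/\cS$ has a simple object.
\end{proposition}

\begin{proof}
Suppose that it has none. Let $n\ge1$ be the least value of $e(X)$ for $X\notin\cS$, and call $X\notin\cS$ \emph{minimal} if $e(X)=n$. Minimal objects are stable. A reduced minimal object is indecomposable, and it is a brick by Lemmas \ref{brick} and \ref{stable}(2). Hence it is an atom.

Since minimal objects are not simple modulo $\cS$, we can define two numbers.
\begin{itemize}
\item Let $\alpha$ be the least value of $e(X,A)$, taken over all morphisms $A\to X$ with $X$ minimal whose image and cokernel both lie outside $\cS$.
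\item Let $\beta$ be the least value of $e(B,X)$, taken over all morphisms $X\to B$ with $X$ minimal whose image and kernel both lie outside $\cS$.
\end{itemize}
Duality exchanges $\alpha$ and $\beta$.

Choose $f_0\colon A\to X$ attaining $\alpha$. Replacing $A$ by its image and then peeling $A\oplus X$, we may assume that $A\oplus X$ is reduced and that $\ker f_0\in\cS$. Then $X$ is a brick, and no nonzero morphism $A\to X$ has its image in $\cS$.

Put $I=f_0(A)$ and $B=X/I$. We have $e(X,I)=\alpha\ge e(I)\ge n$ and $\Hom(X,I)=0=\Hom(B,X)$. Applying $\Hom(-,X)$ to $0\to I\to X\to B\to0$ gives
\begin{equation}\label{ab}
\beta\le e(B,X)=h(I,X)+n-1-e(I,X),\qquad h(I,X)\le h(A,X).
\end{equation}

\emph{Case $n\ge2$.} We first record a consequence of Lemma \ref{stable}(1):
\begin{equation}\label{onto}
\text{if }f\colon A\to Y\text{ has kernel in }\cS,\text{ then }f^*\colon\Ext^1(Y,A)\to\Ext^1(A,A)\text{ is surjective.}
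\end{equation}
Let $f\colon A\to X$ be nonzero, with kernel $K$ and image $J$. Then $e(X,J)\ge e(J)\ge n$ and $h(X,J)\le1$. Hence
\[e(X,K)\le e(X,A)-e(X,J)+h(X,J)<\alpha.\]
If $K$ were outside $\cS$, the restriction of $f_0$ to $K$ would contradict the definition of $\alpha$. So $K\in\cS$. Now \eqref{onto} and Lemma \ref{Hopf} give the Clifford-type inequality
\[\alpha\ge h(A,X)+e(A)-1.\]
With \eqref{ab}, we obtain $\beta\le\alpha-(e(A)-n)-e(I,X)\le\alpha$. By duality $\alpha\le\beta$, so equality holds throughout:
\[\alpha=\beta,\qquad e(A)=n,\qquad e(I,X)=0,\qquad h(A,X)=\alpha-n+1.\]
In particular $A$ is minimal, and hence an atom. Applying $\Hom(-,A)$ to $0\to I\to X\to B\to 0$, and using $h(I,A)\le1$ and $e(I,A)\ge e(I)\ge n$, we find
\begin{equation}\label{small}
e(B,A)\le h(I,A)+e(X,A)-e(I,A)\le\alpha-n+1<\alpha.
\end{equation}

We have $\Ext^1(\ker f_0,X)=0$ by Lemma \ref{stable}(1), so $\Ext^1(A,X)=0$. Thus there is an exact sequence
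\[0\to\Hom(A,I)\to\Hom(A,X)\to\Hom(A,B)\to\Ext^1(A,I)\to0.\]
Proposition \ref{atom}, applied to $A$, gives $h(A,I)=1$ and $e(A,I)=n$. Hence $h(A,B)=\alpha$.

Suppose that $g\colon A\to B$ has its image in $\cS$. Its class in $\Ext^1(A,I)$ vanishes on $\ker g$, and so it is zero by Proposition \ref{atom}(3). Thus $g$ lifts to some $f\colon A\to X$, which factors through $I$ modulo $\cS$. By Proposition \ref{atom}(2), $f$ is a multiple of $f_0$ modulo $\cS$, and hence in $\cA$. So $g=0$.

Consequently, every nonzero $g\colon A\to B$ has its image outside $\cS$. Since $A$ is minimal and $e(B,A)<\beta$, the kernel of $g$ lies in $\cS$. Now \eqref{onto} and Lemma \ref{Hopf} give $e(B,A)\ge h(A,B)=\alpha$. This contradicts \eqref{small}.

\emph{Case $n=1$.} Now $\chi(X,X)=0$. We claim that $f_*\colon\Ext^1(X,A)\to\Ext^1(X,X)=k$ is nonzero for every nonzero $f\colon A\to X$.

Suppose that $f_*=0$, and let $J$ be the image of $f$. Then $e(X,X/J)=1$. By Lemma \ref{stable}(1), no quotient $Q$ of $X$ with $e(X,Q)=1$ lies in $\cS$. In particular $X/J\notin\cS$, so $e(X,J)=\alpha$.

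Consider all subobjects $J\subseteq J'\subseteq X$ with $e(X,X/J')=1$ and $e(X,J')=\alpha$. Choose one for which $\chi(J,J')$ is maximal; this is possible as $\chi(J,J')\le h(J,X)$. We have $\chi(X,X/J')=-\chi(X,J')=\alpha$, so $h(X,X/J')=\alpha+1\ge2$. There is thus a nonzero $g\colon X\to X/J'$ inducing the zero map on $\Ext^1(X,-)$. Write $K$ for its kernel and $J''/J'$ for its image. Then $e(X,X/J'')=1$, so $X/J''\notin\cS$, and
\[\alpha\le e(X,J'')=-\chi(X,J'')=\alpha+\chi(X,K)=\alpha-e(X,K).\]
Hence $e(X,K)=0$ and $e(X,J'')=\alpha$. So $K$ is rigid and lies in $\cS$, and $\Ext^1(J,K)=0$. Also $\Hom(J,K)=0$, since no nonzero morphism $A\to X$ has its image in $\cS$. Therefore
\[\chi(J,J'')-\chi(J,J')=\chi(J,X)=-\chi(X/J,X)=e(X/J,X)\ge e(X/J)\ge1.\]
This contradicts the choice of $J'$ and proves the claim.

The claim gives $h(A,X)\le\alpha$, so $\beta\le\alpha$ by \eqref{ab}. By duality, equality holds. Thus $h(I,X)=\alpha=e(X,I)$ and $\Ext^1(I,X)=0=\Hom(X,I)$. By the claim, the pairing $\Hom(I,X)\times\Ext^1(X,I)\to\Ext^1(X,X)$ is nondegenerate in the first variable, and hence perfect. So $X$ is spherical on $I$.

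By Corollary \ref{pair}, $X$ lies in a classical subcategory. By (N) and Proposition \ref{classical}(1), this subcategory is generated by rigid objects. Hence $X\in\cS$, a contradiction.
\end{proof}

\begin{theorem}\label{main}
If $\cA$ satisfies {\rm(N)}, then $\gen G$ has finite length for every $G\in\cA$.
\end{theorem}

\begin{proof}
The union of a chain of locally finite Serre subcategories is locally finite. So there is a maximal one, say $\cS$. By Proposition \ref{rigid}, it contains all rigid objects. By Corollary \ref{simple}, the quotient $\cA/\cS$ has no simple object. Proposition \ref{exists} gives $\cS=\cA$.
\end{proof}

\subsection{Proof of the classification}
We no longer assume (N).

\begin{proof}[Proof of Theorem \ref{A} and Corollary \ref{union}]
Let $\cA=\gen G$ be connected. If (N) holds, then $\cA$ has finite length by Theorem \ref{main}, so $\cA\cong\nil Q$ for a finite quiver $Q$. If (N) fails, then Proposition \ref{factor} and Lemma \ref{univ} show that $G$ lies in a classical wide subcategory. So $\cA$ is classical.

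For the corollary, an arbitrary $\cA$ is the directed union of its subcategories $\gen G$. Each of these has finitely many components, and each component is finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that (N) fails. Then $\cA=\Ser(\cC)$ for a classical subcategory $\cC$. As long as $\cC\ne\cA$, Lemma \ref{univ}(3) enlarges $\cC$ by a nonzero rigid object of $\cC^\perp$, and the result is again classical. Repeating this builds an exceptional sequence, so the process stops. Hence $\cA$ is classical.

Suppose that (N) holds. Let $\cC$ be generated by an exceptional sequence of maximal length. Then $\cC$ is classical, $\cB={}^\perp\cC$ has no nonzero rigid objects, and $\cC$ and $\cB$ together generate $\cA$. We claim that every $G\in\cB$ has length at most $e(G)$ in $\cB$. Given this, Lemma \ref{glue}(1) shows that $\cA$ has finite length, so $\cA\cong\nil Q$.

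By Theorem \ref{main}, any finite chain of subobjects of $G$ in $\cB$ lies in a wide subcategory $\nil Q'$ of $\cB$. Here $Q'$ has a loop at every vertex. It therefore suffices to prove the claim in $\nil Q'$, where we use induction on the length $d$ of $G$.

If $G$ is supported at a single vertex with $g\ge1$ loops, then $e(G)=h(G,G)+(g-1)d^2$. This is at least $d$, since $h(G,G)\ge d$ when $g=1$. Otherwise, let $S$ be a simple subobject of $G$, and let $A$ be the largest subobject of $G$ in $\gen S$. Then $0\ne A\ne G$ and $\Hom(A,G/A)=0$. Lemma \ref{ineq} gives $e(G)\ge e(A)+e(G/A)$, and the claim follows.

For the last statement of the theorem, note that a vertex without loops gives an exceptional object of $\nil Q$. Likewise, $\coh\bX$ has an exceptional object if $\bX$ has a nontrivial weight or if its underlying curve is rational.
\end{proof}

We end with two consequences of Theorem \ref{A}.

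\begin{corollary}
Let $\cA$ be an Ext-finite hereditary category.
\begin{enumerate}
\item If $\cA$ is finitely generated, then it is numerically finite.
\item If $D^b\cA$ has a strong generator, then $\cA$ is classical.
\end{enumerate}
\end{corollary}

\begin{proof}
Both families in Theorem \ref{A} are numerically finite, which proves (1). In (2), $D^b\cA$ is saturated by \cite[Theorem 1.3]{BV}. By the proof of Proposition \ref{classical}(1), the quivers occurring in Theorem \ref{A} are then acyclic.
\end{proof}

\end{document}
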